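\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\acou}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{\op{tr}}
\newcommand{\Tr}{\op{Tr}}
\newcommand{\Str}{\op{Str}}
\newcommand{\Ch}{\op{Ch}}
\newcommand{\Cl}{\op{Cl}}
\newcommand{\avg}{\op{avg}}
\newcommand{\osc}{\op{osc}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sD}{{/\!\!\!\!D}}
\newcommand{\sS}{{/\!\!\!\!\!\;S}}
\numberwithin{equation}{section}

\begin{document}
\title{THE LOCAL INDEX FORMULA AT OPTIMAL REGULARITY}
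\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local index theorem in even dimension $n\geq4$ for uniformly positive and bounded $W^{1,n}$ metrics and $L^n$ connections with curvatures in $L^{n/2}$. The supertrace of the heat kernel converges to the Atiyah-Singer form in $L^1$ and almost everywhere. Convergence in the sense of distributions persists for rougher data, such as $C^{1,s}$ metrics and $C^s$ connections with $s>1-2/n$. Counterexamples show that these results give the exact range of Sobolev and H\"older exponents for both $L^1$ and distributional convergence.
\end{abstract}

\maketitle

Let $\sD$ be a twisted Dirac operator on a closed spin manifold $M$ of even dimension $n$, and let $k_t(x,y)$ be the kernel of $e^{-t\sD^2}$. The local index theorem says that
\begin{equation}\label{eq:LIT}
\lim_{t\to0^+}\Str_xk_t(x,x)=\Omega,\qquad \Omega=(2i\pi)^{-\frac n2}[\hat A(R^M)\wedge\Ch(F^\cE)]^{(n)}.
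\end{equation}
It is due to Patodi, Gilkey and Atiyah-Bott-Patodi~\cite{ABP}, and has analytic proofs by Bismut~\cite{Bi} and Getzler~\cite{Ge} (see also~\cite{BGV}). Ponge~\cite{Po} gave a short proof by means of the Volterra calculus and used it to compute the Connes-Moscovici (CM) cocycle~\cite{CM} of a Dirac spectral triple. His method was extended to the equivariant case in~\cite{PW}.

In these works the metric and the connection are smooth. The supertrace is a difference of two quantities of size $t^{-n/2}$, so it is not clear that the cancellation survives when there is no asymptotic expansion. The best result in this direction that we know of is due to Br\"uning~\cite{Br}. He proved a local index theorem for $C^{1,1}$ structures and suggested that this is close to the minimal requirement. For the signature operator there are ``almost local'' formulas of a different kind under much weaker assumptions (\cite{CST}, \cite{MW}).

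In this paper we find the exact range of validity of~(\ref{eq:LIT}) on the Sobolev scale, for every even $n\geq4$. Say that the data are of class $W^{s,p}$, with $s\geq0$ and $1\leq p\leq\infty$, when the metric is comparable to a smooth one, and its first derivatives and the connection forms lie in $W^{s,p}$. Then the local index theorem holds for all data of class $W^{s,p}$:\smallskip

- in $L^1$ if, and only if, $(1+s)p\geq n$ and $s\geq1$;\smallskip

- in the sense of distributions if, and only if, $(1+s)p\geq n$ and $s>1-\frac2n$.\smallskip

\noindent A $C^{1,1}$ metric corresponds to $s=1$ and $p=\infty$. For the first assertion we only need data of class $L^n$ with curvatures in $L^{n/2}$, which is the natural condition for $\Omega$ to be integrable, and we also get convergence almost everywhere (Theorem~\ref{thm:strong}). In the second one the curvature need not be a function, and $\Omega$ is defined by continuity from smooth data (Theorem~\ref{thm:weak}). Necessity is proved in Theorem~\ref{thm:sharp}. We do not treat surfaces, where the Sobolev inequality that we use fails.

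The exponent $1-\frac2n$ is the one found by Brezis and Nguyen~\cite{BN} for Jacobians of $\frac n2$ functions. Characteristic forms of rough data have been studied, without heat kernels, in~\cite{Uh2} and~\cite{BO}.

As in Getzler's proof, the cancellation comes from counting Clifford degrees. We replace the rescaling by a complex parameter $z$ in front of the connection form. The supertrace is then a bounded holomorphic function of $z$ vanishing to order $\frac n2$. The Schwarz lemma bounds it by the $\frac n2$-th power of the $L^n$ norm of the connection form, in any gauge we like. The smooth theorem is used to identify the limit.

Here is the plan of the paper. Section~\ref{sec.heat} collects estimates for heat operators with rough coefficients, and Section~\ref{sec.dirac} applies them to Dirac operators. The strong and weak forms of the local index formula are proved in Sections~\ref{sec.strong} and~\ref{sec.weak}. The counterexamples are in Section~\ref{sec.sharp}.

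\section{Heat operators with critical coefficients}\label{sec.heat}
In this section we adapt some classical energy estimates to our needs. We assume $n\geq3$. Let $B\subset\R^n$ be a ball of radius $\rho$. We write $\tau B$ for the concentric ball of radius $\tau\rho$ and $\avg_B$ for the mean value on $B$. We put $\osc_Bu=\inf_c\avg_B|u-c|$, where $c$ ranges over constants.

Consider an operator on $\C^d$-valued functions of the form
\begin{equation}\label{eq:Delta}
\Delta=-\partial_jg^{ij}\partial_i+W,\qquad W=b^i\partial_i+\partial_i\tilde b^i+V.
\end{equation}
Products are compositions of operators. The matrix $(g^{ij})$ is measurable, real and symmetric, with eigenvalues in $[\Lambda^{-1},\Lambda]$, and $b^i,\tilde b^i,V$ take values in $M_d(\C)$. The quantity
\[
|W|_B=\|b\|_{L^n(B)}+\|\tilde b\|_{L^n(B)}+\|V\|_{L^{n/2}(B)}
\]
is dilation invariant. By the Sobolev inequality $\Delta$ maps $H^1(B)$ to $H^{-1}(B)$, and there is $\delta_0=\delta_0(n,d,\Lambda)>0$ such that $|W|_B\leq2\delta_0$ implies
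\[
|\acou{Wu}{v}|\leq(2\Lambda)^{-1}\|\partial u\|\,\|\partial v\|,\qquad u,v\in H^1_0(B).
\]
When $|W|_B\leq2\delta_0$ we say that $\Delta$ is \emph{tame} on $B$. Its Dirichlet realization $\Delta_B$ is then $m$-sectorial with vertex $0$ and half-angle $\pi/4$. Hence (see~\cite[Chap.~VI and IX]{Ka}), for $l\geq0$,
\begin{equation}\label{eq:analytic}
\|\Delta_B^le^{-t\Delta_B}\|\leq C_lt^{-l},\qquad\|\partial\Delta_B^le^{-t\Delta_B}\|\leq C_lt^{-l-\frac12}.
\end{equation}
The singular values of the inclusion of $H^1_0(B)$, normed by $\|\partial u\|$, into $L^2(B)$ satisfy $\mu_k\leq C\rho k^{-1/n}$, $k\geq1$. Writing $e^{-t\Delta_B}$ as a product of $N$ equal factors, we get
\begin{equation}\label{eq:singular}
\mu_k(e^{-t\Delta_B})\leq C_N(\rho/\sqrt t)^Nk^{-N/n}\qquad\text{for all }N\geq0.
\end{equation}

By a \emph{global operator} we mean an operator on a closed manifold which is locally of the form~(\ref{eq:Delta}) and is defined by a bounded form on $H^1$ such that $\|u\|_{H^1}^2\leq C\Re\acou{\Delta u}u+C\|u\|^2$. It satisfies (\ref{eq:analytic})--(\ref{eq:singular}) with $\rho=1$ for $t\leq1$. It \emph{extends} $\Delta_B$ if it is given by $\Delta$ on the coordinate ball $B$. In that situation we assume $\rho\leq1$, and constants may depend on the bounds of the form and on a lower bound for $\rho$.

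If $T=\sum\acou{\cdot}{v_\nu}u_\nu$ with $\sum\|u_\nu\|\|v_\nu\|<\infty$, its diagonal is the integrable function $T(x,x)=\sum u_\nu(x)v_\nu(x)^*$. It depends only on $T$, and its $L^1$ norm is at most the trace norm $\|T\|_1$.

\begin{lemma}\label{lem:local}
Let $\Delta$ be tame on $B$. Let $\Delta'$ be either a global extension of $\Delta_B$, or $\Delta_{2B}$ if $\Delta$ is tame on $2B$. Then, for $t\leq\rho^2$ and all $N$,
\[
\|1_{B/2}(e^{-t\Delta'}-e^{-t\Delta_B})1_{B/2}\|_1\leq C_N(\sqrt t/\rho)^N.
\]
\end{lemma}
\begin{proof}
Let $f\in L^2(B/2)$. The function $w(t)=(e^{-t\Delta'}-e^{-t\Delta_B})f$ solves $\partial_tw+\Delta w=0$ weakly in $B$, with $w(0)=0$ and $\|w(t)\|\leq C\|f\|$. For real $\chi\in C_c^\infty(B)$, the Leibniz rule and the Sobolev inequality give
\[
\Re\acou{\Delta w}{\chi^2w}\geq\Re\acou{\Delta(\chi w)}{\chi w}-C\|w\partial\chi\|^2-C\|w\partial\chi\|\,\|\partial(\chi w)\|\geq-C'\|w\partial\chi\|^2.
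\]
Thus $\|\chi w(t)\|^2\leq C\int_0^t\|w(\tau)\partial\chi\|^2d\tau$. Using $N$ nested cut-offs between $B/2$ and $B$, we get the estimate in operator norm. By~(\ref{eq:singular}) the singular values of our operator are also at most $C(\rho/\sqrt t)^{4n}k^{-4}$. The geometric mean of the two bounds is summable in $k$, and $N$ is arbitrary.
\end{proof}

\begin{lemma}\label{lem:cont}
Let $\Delta_\nu$ and $\Delta$ be Dirichlet realizations of tame operators on the same ball, or global operators with uniform bounds. Assume that $g_\nu^{ij}\to g^{ij}$ in measure and that $|W_\nu-W|_B\to0$ (on all coordinate balls in the global case). Then $e^{-t\Delta_\nu}\to e^{-t\Delta}$ in trace norm for each $t>0$.
\end{lemma}
\begin{proof}
The operators $\Delta_\nu-\Delta:H^1\to H^{-1}$ are uniformly bounded and tend strongly to $0$. Let $\lambda$ lie outside a sector containing all the numerical ranges. Then $(\Delta-\lambda)^{-1}$ is compact from $L^2$ to $H^1$, and the $(\Delta_\nu-\lambda)^{-1}$ are uniformly bounded from $H^{-1}$ to $L^2$. By the resolvent identity the resolvents converge in norm. So do the heat operators, by Cauchy's formula. The uniform bound~(\ref{eq:singular}) turns this into convergence in trace norm.
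\end{proof}

The next lemma is only needed for convergence almost everywhere.

\begin{lemma}\label{lem:osc}
Let $\Delta$ be tame on $B$, with $|W|_{\tau B}\leq C_0\tau^{1/2}$ for $0<\tau\leq1$. Let $k_t$ be the heat kernel of $\Delta_B$ or of a global extension. There are $\vartheta,N_0>0$, depending only on $n$ and $\Lambda$, such that
\[
\osc_{\tau B}k_t(x,x)\leq C\rho^{-n}(\rho/\sqrt t)^{N_0}\tau^\vartheta,\qquad t\leq\rho^2,\quad0<\tau\leq1.
\]
\end{lemma}
\begin{proof}
We may assume $\rho=1$. Let $u\in H^1(B)$ and $u'=\Delta u\in L^2(B)$. Put
\[
\varphi(\tau)=\tau^{1-\frac n2}\|\partial u\|_{L^2(\tau B)},\qquad\psi(\tau)=\tau^{-\frac n2}\|u\|_{L^2(\tau B)},
\]
and define $\psi'$ likewise from $u'$. Let $v\in u+H^1_0(\tau B)$ solve $\partial_jg^{ij}\partial_iv=0$. Testing the equation against $u-v$ gives
\[
\tau^{1-\frac n2}\|\partial(u-v)\|_{L^2(\tau B)}\leq C\tau^{\frac12}(\varphi(\tau)+\psi(\tau))+C\tau^2\psi'(\tau).
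\]
Apply the De Giorgi-Nash theorem~\cite[Chap.~8]{GT} and Caccioppoli's inequality to each component of $v$. This gives $\|\partial v\|_{L^2(\lambda\tau B)}\leq C\lambda^{\frac n2-1+\vartheta_0}\|\partial u\|_{L^2(\tau B)}$ for $\lambda\leq1$, with $\vartheta_0>0$. So we can fix $\lambda=\lambda(n,\Lambda)\leq\frac1{16}$ such that the values at $\tau=\lambda^k$ satisfy
\begin{equation}\label{eq:iteration}
\varphi_{k+1}\leq\tfrac14\varphi_k+C\lambda^{k/2}(\varphi_k+\psi_k)+C\lambda^{2k}\psi_k',\qquad\psi_{k+1}\leq\psi_k+C_1\varphi_k.
\end{equation}
The second inequality follows from Poincar\'e's. Then $S_k=\psi_k+2C_1\varphi_k$ satisfies $S_{k+1}\leq(1+C\lambda^{k/2})S_k+C\lambda^{2k}\psi'_k$. Hence $\psi'_k=\op O(\lambda^{-ak})$ implies $S_k=\op O(\lambda^{-\max(a-1,0)k})$.

Now suppose that $\sum_{l\leq n}\|\Delta^lu\|_{H^1(B)}\leq1$. Start from $\Delta^nu$, for which we can take $a=\frac n2$, and apply the above implication $n$ times. We find that $\varphi_k$, $\psi_k$ and $\psi_k'$ are bounded, and then~(\ref{eq:iteration}) gives $\varphi_k\leq C2^{-k}$. With $\lambda^\vartheta=\frac12$ we obtain
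\begin{equation}\label{eq:holder}
\avg_{\tau B}|u|^2\leq C,\qquad\avg_{\tau B}|u-\avg_{\tau B}u|^2\leq C\tau^{2\vartheta}.
\end{equation}

Finally, $k_t(x,x)=\sum u_\nu(x)v_\nu(x)^*$, where $u_\nu=e^{-t\Delta/2}f_\nu$, $v_\nu=e^{-t\Delta^*/2}f_\nu$ and $(f_\nu)$ is an orthonormal basis. By (\ref{eq:analytic})--(\ref{eq:singular}) we have $\sum_\nu\sum_{l\leq n}\|\Delta^lu_\nu\|^2_{H^1}\leq Ct^{-N_0}$, and likewise for $\Delta^*$ and $v_\nu$. The lemma follows from~(\ref{eq:holder}) and the Cauchy-Schwarz inequality.
\end{proof}

\section{Dirac operators of rough metrics and connections}\label{sec.dirac}
In this section we define the Dirac operator and prove the basic cancellation estimate. Let $(M,g_0)$ be a smooth closed Riemannian spin manifold of dimension $n\geq3$ with spinor bundle $\sS$. Let $\cE$ be a smooth Hermitian bundle of rank $q\geq1$. A \emph{pair} $(g,\nabla^\cE)$ consists of a measurable metric with $C^{-1}g_0\leq g\leq Cg_0$ and a unitary connection on $\cE$, written locally as $d+A$.

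\begin{definition}
A pair is of class $W^{s,p}$ if $a=(\partial g,A)$ is locally in $W^{s,p}$ in smooth trivializing coordinates. It is admissible if it is of class $L^n$. A sequence of admissible pairs converges if the metrics are uniformly comparable to $g_0$ and converge in $W^{1,n}$, and the connection forms converge in $L^n$.
\end{definition}

For noninteger $s$ we use the Slobodeckij spaces, with $W^{s,\infty}=C^s$. By mollification, every admissible pair is a limit of smooth pairs. These can be taken bounded in $W^{s,p}$ if the pair is of class $W^{s,p}$ with $s<1$.

As in~\cite{BG}, we use $(g^{-1}g_0)^{1/2}$ to map $g_0$-orthonormal frames to $g$-orthonormal frames, so that $\sS$ is also the spinor bundle of $g$. We let operators act on half-densities with values in $\sS\otimes\cE$. Then the spaces $L^2$ and $H^1$ do not depend on the pair, and diagonals of kernels are densities.

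In a chart we get a $g$-orthonormal frame $e=(e_a^i)$, which is a smooth function of $(x,g(x))$, and its coframe $(\theta^a)$. The Clifford generators $c^a=c(\theta^a)$ are constant matrices with square $-1$. The Dirac operator is
\begin{equation}\label{eq:dirac}
\sD=c(dx^i)\nabla_i,\qquad\nabla_i=\partial_i+\beta_i+\Gamma_i,\qquad\beta=-\tfrac14d\log\det g.
\end{equation}
Here $\Gamma$ is the sum of the spin connection form and $A$. It takes values in the Lie algebra $\fg$ of $G=\op{Spin}(n)\times U(q)$. With $\Theta=\sum\theta^ac^a$ we have
\begin{equation}\label{eq:torsion}
\Gamma=\Phi(x,g)a+\Phi_0(x,g),\qquad d\Theta+\Gamma\wedge\Theta+\Theta\wedge\Gamma=0,
\end{equation}
where $\Phi$ and $\Phi_0$ are smooth. The second equation says that the torsion vanishes. The curvature $K=d\Gamma+\Gamma\wedge\Gamma$ is a distribution, whose two components represent $R^M$ and $F^\cE$.

Let $\cC_l\subset\Cl(\R^n)\otimes M_q(\C)$ be spanned by the elements of Clifford degrees $l,l-2,\ldots$, so that $\fg\subset\cC_2$. For $X\in\fg_\C$ let $P^{ij}X\in\cC_2$ be obtained from $\frac14[c(dx^i),c(dx^j)]X$ by discarding the part of degree $4$. For \emph{any} $\fg_\C$-valued one-form $\Gamma\in L^n$ define
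\begin{equation}\label{eq:model}
\begin{gathered}
\Delta[e,\Gamma]=-(\partial_j-\beta_j+\Gamma_j)g^{ij}(\partial_i+\beta_i+\Gamma_i)+[\partial_i,Y^i]+Z,\\
Y^i=2P^{ij}\Gamma_j,\qquad Z=P^{ij}[\Gamma_i,\Gamma_j]-2(\partial_iP^{ij})\Gamma_j.
\end{gathered}
\end{equation}
Thus $[\partial_i,Y^i]+Z$ is multiplication by $P^{ij}K_{ij}$. The operator $\Delta[e,\Gamma]$ has the form~(\ref{eq:Delta}). Its coefficients $b,\tilde b$ are linear in $(\partial e,\Gamma)$ and $V$ is quadratic, with coefficients that are smooth functions of $e$.

\begin{lemma}\label{lem:lich}
Let $e$ be a frame on a ball $B$ with $e,e^{-1}\in L^\infty$ and $\partial e\in L^n$, and let $A\in L^n$. Let $\Gamma$ and $\sD$ be the associated connection form and Dirac operator. Then, for $u\in H^1(B)$ and $v\in H^1_0(B)$,
\[
\acou{\sD u}v=\acou u{\sD v},\qquad\acou{\sD u}{\sD v}=\acou{\Delta[e,\Gamma]u}v.
\]
\end{lemma}
\begin{proof}
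For smooth data the second equality is the Lichnerowicz formula: the part of degree $4$ of $\frac12c(dx^i)c(dx^j)K_{ij}$ vanishes by the first Bianchi identity. In general we may take $v\in C_c^\infty(B)$ and mollify $e$ and $A$ at scale $\tau$. By Poincar\'e's inequality $\avg_{B(x,\tau)}|e-e_\tau(x)|\leq C\|\partial e\|_{L^n(B(x,\tau))}$, which tends to $0$ uniformly. So the frames $e_\tau$ are uniformly invertible, and both equalities pass to the limit.
\end{proof}

Integrated Lichnerowicz formulas for rough metrics are well known in the study of scalar curvature (\cite{LL}, \cite{Le}, \cite{Lo}).

\begin{proposition}\label{prop:sa}
For an admissible pair, $\sD$ is selfadjoint with domain $H^1$ and $\sD^2$ is a global operator. For $t>0$ the operator $e^{-t\sD^2}$ depends continuously on the pair in trace norm.
\end{proposition}
\begin{proof}
The operator $\Delta[e,\Gamma]$ is tame on all sufficiently small balls. So Lemma~\ref{lem:lich} and a partition of unity give $\|u\|_{H^1}\leq C\|(\sD\pm i)u\|$. The constant is uniform when the metrics are uniformly comparable and the functions $|a|^n$ are uniformly integrable. Along the segment joining our pair to a smooth one, $\sD:H^1\to L^2$ is norm continuous. By the continuity method $\sD\pm i$ is onto, so $\sD$ is selfadjoint. The last assertion follows from Lemma~\ref{lem:cont}.
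\end{proof}

A \emph{gauge} on $B$ is a map $h\in W^{1,n}(B,G)$. It acts unitarily on $L^2$ and preserves $H^1_0$. It turns $e$ into another $g$-orthonormal frame $e^h$, and $\Gamma$ into $\Gamma^h=h^{-1}dh+h^{-1}\Gamma h$. By Lemma~\ref{lem:lich} we have $h^{-1}\Delta[e,\Gamma]h=\Delta[e^h,\Gamma^h]$. Moreover,
\begin{equation}\label{eq:dh}
|dh|+|\partial e^h|\leq C(|\partial e|+|\Gamma|+|\Gamma^h|).
\end{equation}
We measure the distance to flatness on $B$ by
\[
\eps(B)=\inf_h\|\Gamma^h\|_{L^n(B)}.
\]

Fix an admissible pair and cover $M$ by finitely many relatively compact open subsets of charts. From now on balls are coordinate balls of radius at most $\rho_0\leq1$ centered in these sets. Choose $\delta>0$ such that the lower order part of $\Delta[e',\Gamma']$ satisfies $|W|_B\leq\delta_0$ whenever $e'$ is a $g$-orthonormal frame and $\partial e'$, $\Gamma'$ have $L^n(B)$ norms at most $\delta$. Call $h$ \emph{good} if $\partial e^h$ and $\Gamma^h$ have $L^n(B)$ norms at most $\delta/2$. By~(\ref{eq:dh}) we can choose $\rho_0$ so that every gauge with $\|\Gamma^h\|_{L^n(B)}\leq\|\Gamma\|_{L^n(B)}$ is good. Then $\eps(B)$ is also the infimum over good gauges. These choices can be made uniformly along a convergent sequence of pairs.

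Given a center $x$ and $r=\sqrt t\leq\rho_0/2$, let $B_k=B(x,2^kr)$, and let $\kappa$ be the largest integer with $2^\kappa r\leq\rho_0$. If $1\leq k\leq\kappa$ and $\Delta$ is tame on $B_k$, put
\[
T_k(\Delta)=1_{B_0}\big(e^{-t\Delta_{B_k}}-e^{-t\Delta_{B_{k-1}}}\big)1_{B_0},
\]
where the second term is omitted for $k=1$. For a global operator define $T_{\kappa+1}(\Delta)$ in the same way, with $M$ in place of $B_{\kappa+1}$. Write $T_k=T_k(\sD^2)$. By~(\ref{eq:singular}) and Lemma~\ref{lem:local},
\begin{equation}\label{eq:dyadic}
1_{B_0}e^{-t\sD^2}1_{B_0}=\sum_{k=1}^{\kappa+1}T_k,\qquad\|T_k(\Delta)\|_1\leq C_N2^{-kN}.
\end{equation}
In particular $\|T_{\kappa+1}\|_1\leq C_Nr^N$.

For either parity of $n$ the even Clifford algebra acts faithfully on spinors, and the diagonals of these operators take values in $\Cl^{\op{ev}}(\R^n)\otimes M_q(\C)$. Let $\sigma$ be the symbol map $c^{a_1}\cdots c^{a_l}\mapsto\theta^{a_1}\wedge\cdots\wedge\theta^{a_l}$, $a_1<\cdots<a_l$, and put
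\[
\sigma_jT(x)=\tr_\cE\sigma[T(x,x)]^{(2j)},\qquad0\leq2j\leq n.
\]
This $2j$-form with values in densities does not depend on the gauge. If $n=2m$, then $\Str_xT(x,x)$ is $(-2i)^m$ times the coefficient of $\theta^1\wedge\cdots\wedge\theta^n$ in $\sigma_mT$.

\begin{lemma}\label{lem:degree}
Let $e'$ be a $g$-orthonormal frame with $\|\partial e'\|_{L^n(B)}\leq\delta$, and let $\Gamma'\in L^n(B)$ be $\fg$-valued. Then $\exp(-t\Delta[e',z\Gamma']_B)$ is holomorphic in trace norm on the disc $|z|\,\|\Gamma'\|_{L^n(B)}<\delta$. The coefficient of $z^l$ in its Taylor series lies in $\cC_{2l}\otimes\mathcal L(L^2(B))$. In particular its image under $\sigma_j$ is divisible by $z^j$.
\end{lemma}
\begin{proof}
We have $\Delta[e',z\Gamma']=\Delta_0+z\Delta_1+z^2\Delta_2$ as operators from $H^1_0$ to $H^{-1}$, where $\Delta_0$ is scalar and $\Delta_l$ has coefficients in $\cC_{2l}$. The family is tame on the disc, so its resolvent is holomorphic. The Neumann series shows that the coefficient of $z^l$ in the resolvent lies in $\cC_{2l}\otimes\mathcal L(L^2(B))$. Cauchy's formula transfers both facts to the heat operator. Since it is bounded in trace norm, it is also holomorphic in that norm.
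\end{proof}

We shall use the Schwarz lemma in the following form. Let $F$ be a holomorphic function on $|z|<R$, $R>1$, with values in a Banach space. If $F$ is divisible by $z^j$, then $\|F(1)\|\leq R^{-j}\sup\|F\|$ for every continuous seminorm.

\begin{proposition}\label{prop:key}
For $1\leq k\leq\kappa$ and all $N$ we have
\[
\|\sigma_jT_k\|_{L^1(B_0)}\leq C_N2^{-kN}\eps(B_k)^j.
\]
\end{proposition}
\begin{proof}
Let $h$ be a good gauge on $B_k$. The function $\sigma_jT_k(\Delta[e^h,z\Gamma^h])$ is holomorphic for $|z|\,\|\Gamma^h\|_{L^n(B_k)}<\delta$, divisible by $z^j$, and bounded in $L^1$ by $C_N2^{-kN}$. Its value at $z=1$ is $\sigma_jT_k$. Apply the Schwarz lemma and take the infimum over $h$.
\end{proof}

\section{The local index formula (strong form)}\label{sec.strong}
In this section we treat pairs with curvature in $L^{n/2}$. Let $\hat A(R^M)=\det^{\frac12}(\frac{R^M/2}{\sinh(R^M/2)})$ and $\Ch(F^\cE)=\tr e^{-F^\cE}$. In pointwise statements $k_t(x,x)$ means $\sum e^{-t\lambda_\nu}\varphi_\nu(x)\varphi_\nu(x)^*$, where $(\varphi_\nu)$ is an orthonormal eigenbasis of $\sD^2$.

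\begin{theorem}\label{thm:strong}
Let $n\geq3$ and let $(g,\nabla^\cE)$ be an admissible pair whose curvatures $R^M$ and $F^\cE$ are in $L^{n/2}$. Then, for $0\leq2j\leq n$,
\begin{equation}\label{eq:symbol}
\lim_{t\to0^+}t^{\frac n2-j}\sigma_je^{-t\sD^2}=(4\pi)^{-\frac n2}[\hat A(R^M)\wedge\Ch(F^\cE)]^{(2j)}\otimes dv_g\qquad\text{in }L^1.
\end{equation}
If $n$ is even, then $\Str_xk_t(x,x)\to\Omega$ in $L^1$ and almost everywhere.
\end{theorem}

The hypotheses hold for pairs of class $W^{1,n/2}$, by~(\ref{eq:torsion}). By Sobolev embedding they hold for pairs of class $W^{s,p}$ with $s\geq1$ and $(1+s)p\geq n$. For smooth pairs~(\ref{eq:symbol}) is known, with uniform convergence (\cite[Thm.~4.1]{BGV}; see~\cite[Sect.~2 and 5]{Po} for both parities).

\begin{proof}
We use the Coulomb gauges of Uhlenbeck. The codifferential $d^*$ below is the Euclidean one.

\begin{lemma}\label{lem:coulomb}
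If $\rho_0$ is small enough, every ball $B$ carries a good gauge $h$ such that $\Gamma^h\in W^{1,n/2}(B)$, the normal component of $\Gamma^h$ on $\partial B$ vanishes, and
\[
d^*\Gamma^h=0,\qquad d\Gamma^h+\Gamma^h\wedge\Gamma^h=h^{-1}Kh,\qquad\|\Gamma^h\|_{L^n(B)}\leq C\|K\|_{L^{n/2}(B)}.
\]
\end{lemma}
\begin{proof}
Rescale $B$ to the unit ball. For a smooth connection with $\|K\|_{L^{n/2}}$ below a constant depending on $n$ and $G$, such a gauge exists and satisfies $\|\Gamma^h\|_{W^{1,n/2}}\leq C\|K\|_{L^{n/2}}$ (\cite[Thm.~2.1]{Uh1}). In general $d\Gamma=K-\Gamma\wedge\Gamma$ is in $L^{n/2}$. So the mollifications $\Gamma_\nu$ of $\Gamma$ converge in $L^n$, and their curvatures converge in $L^{n/2}$. Their gauges $h_\nu$ are bounded in $W^{1,n}$, since $dh_\nu=h_\nu\Gamma_\nu^{h_\nu}-\Gamma_\nu h_\nu$. Along a subsequence $h_\nu$ converges almost everywhere and weakly in $W^{1,n}$, while $\Gamma_\nu^{h_\nu}$ converges weakly in $W^{1,n/2}$ and strongly in $L^2$. The limit has the stated properties, and it is good by~(\ref{eq:dh}).
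\end{proof}

Differentiating the second equation in~(\ref{eq:torsion}) shows that $R^M$ satisfies the first Bianchi identity almost everywhere. Call $x$ \emph{regular} if this identity holds at $x$, if $x$ is a Lebesgue point of $e$ and of $|\partial e|^n+|\Gamma|^n$, and if $\avg_{B(x,r)}|K-K(x)|^{n/2}\to0$ as $r\to0$. Almost every point is regular.

Put $\alpha_t=t^{\frac n2-j}\sigma_je^{-t\sD^2}$ and let $\alpha$ be the right-hand side of~(\ref{eq:symbol}). We identify them with their components in the chart. For $0\leq l\leq\kappa$ put $\alpha^l_t=r^{n-2j}\sum_{k=1}^l\sigma_jT_k$. Lemma~\ref{lem:coulomb} gives $\eps(B_k)\leq C4^kr^2(\avg_{B_k}|K|^{n/2})^{2/n}$. So, by Proposition~\ref{prop:key},
\begin{equation}\label{eq:tail}
\avg_{B_0}|\alpha_t-\alpha_t^l|\leq Cr+C\sum_{l<k\leq\kappa}2^{-k}\big(1+\avg_{B_k}|K|^{n/2}\big).
\end{equation}

\begin{lemma}\label{lem:blowup}
If $x$ is regular, then $\avg_{B(x,\sqrt t)}|\alpha_t-\alpha(x)|\to0$ as $t\to0^+$.
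\end{lemma}
\begin{proof}
Fix $l\geq1$ and let $h$ be the gauge of Lemma~\ref{lem:coulomb} on $B_l$. On the fixed ball $U=B(0,2^l)$ put
\[
h_r(y)=h(x+ry),\qquad e_r(y)=e^h(x+ry),\qquad\Gamma_{r,i}(y)=r^{-1}\Gamma_i^h(x+ry).
\]
Then $\Gamma_r$ is bounded in $L^n(U)$, and the dilation turns $r^2\Delta[e^h,\Gamma^h]$ into $\Delta[e_r,r^2\Gamma_r]$. By~(\ref{eq:dh}), $dh_r$ and $\partial e_r$ tend to $0$ in $L^n(U)$. After multiplying $h$ on the right by a constant element of $G$, we may assume that $h_r\to1$ in measure. Then $e_r\to e(x)$ in measure, and
\[
d\Gamma_r=h_r^{-1}K(x+r\,\cdot)h_r-r^2\Gamma_r\wedge\Gamma_r\longrightarrow K(x)\qquad\text{in }L^{n/2}(U).
\]
The form $\Gamma_0=\frac12K_{ik}(x)y^idy^k$ is coclosed, has no normal component, and satisfies $d\Gamma_0=K(x)$. A coclosed one-form $\omega$ on a ball with no normal component satisfies $\|\omega\|_{W^{1,n/2}}\leq C\|d\omega\|_{L^{n/2}}$ (\cite[Thm.~5.1]{We}). Hence $\Gamma_r\to\Gamma_0$ in $L^n(U)$.

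Let $F_r(z)$ be the restriction to the unit ball of $\sigma_j\exp(-\Delta[e_r,z\Gamma_r]_U)$, and define $F_0$ in the same way from $e(x)$ and $\Gamma_0$. On a fixed disc these functions are holomorphic, uniformly bounded in $L^1$ and divisible by $z^j$. By Lemma~\ref{lem:cont}, $F_r(z)\to F_0(z)$ for each $z$. Therefore, in $L^1$ of the unit ball,
\[
\alpha^l_t(x+r\,\cdot)=r^{-2j}F_r(r^2)=\frac1{2i\pi}\oint\frac{F_r(z)\,dz}{z^j(z-r^2)}\longrightarrow\frac1{2i\pi}\oint\frac{F_0(z)\,dz}{z^{j+1}}.
\]
The limit depends only on $l$, $e(x)$ and $K(x)$.

Since $R^M(x)$ is an algebraic curvature tensor, there is a smooth pair with the same values $g(x)$, $R^M(x)$ and $F^\cE(x)$, hence with the same $e(x)$, $K(x)$ and $\alpha(x)$. Let $\tilde\alpha_t$ be the analogue of $\alpha_t$ for this pair. Applying the above and~(\ref{eq:tail}) to both pairs gives $\limsup_{t\to0}\avg_{B_0}|\alpha_t-\tilde\alpha_t|\leq C(x)2^{-l}$. Now $l$ is arbitrary, and $\avg_{B_0}|\tilde\alpha_t-\alpha(x)|\to0$ by the smooth case of~(\ref{eq:symbol}).
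\end{proof}

We can now prove~(\ref{eq:symbol}). By~(\ref{eq:tail}) with $l=0$, the functions $x\mapsto\avg_{B(x,r)}|\alpha_t-\alpha(x)|$ are bounded by $|\alpha|+C+C\phi_r*|K|^{n/2}$, where $\phi_r$ is a probability density and $K$ is cut off to a compact part of the chart. So they are uniformly integrable, and by Lemma~\ref{lem:blowup} they tend to $0$ in $L^1$. The functions $x\mapsto\avg_{B(x,r)}|\alpha-\alpha(x)|$ also tend to $0$ in $L^1$. By Fubini's theorem $\alpha_t\to\alpha$ in $L^1$.

It remains to prove convergence almost everywhere when $n=2m$. Write $\Omega_t=\Str_xk_t(x,x)$. Almost every point is a Lebesgue point of all the $\Omega_t$ at once. Indeed it suffices that it be a Lebesgue point of each $\varphi_\nu\varphi_\nu^*$ and of each $\tr k_{1/l}$, $l\geq1$, because for $t>1/l$ the tail $\lambda_\nu\geq\lambda$ of the series is bounded by $e^{-(t-1/l)\lambda}\tr k_{1/l}$. Fix such a point $x$ which is also regular. From now on $\rho_0$ and the constants may depend on $x$.

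Let $B=B_k$ have radius $\rho$, let $h$ be the gauge of Lemma~\ref{lem:coulomb}, and put $\phi(\tau)=\|\Gamma^h\|_{L^n(\tau B)}$. We claim that
\begin{equation}\label{eq:morrey}
\phi(\tau)\leq C\rho^2\tau^{1/2},\qquad0<\tau\leq1.
\end{equation}
Convolve $1_{\tau B}d\Gamma^h$ with the fundamental solution of $d+d^*$. By the Hardy-Littlewood-Sobolev inequality the result has $L^n$ norm at most $C\|d\Gamma^h\|_{L^{n/2}(\tau B)}$. It differs from $\Gamma^h$ by a form which is harmonic on $\tau B$. Hence, for $\lambda\leq1$,
\[
\phi(\lambda\tau)\leq C\lambda\phi(\tau)+C\phi(\tau)^2+C\rho^2\tau^2,\qquad\phi(1)\leq C\rho^2.
\]
Choose $\lambda$ and then $\rho_0$ so that $C\lambda+C\phi(1)\leq\frac12\lambda^{1/2}$. Iterating gives~(\ref{eq:morrey}).

By (\ref{eq:morrey}), (\ref{eq:dh}) and the regularity of $x$, there is $c>0$ such that $\Delta[e^h,z\Gamma^h]$ satisfies the hypotheses of Lemma~\ref{lem:osc} uniformly for $|z|<c\rho^{-2}$. We may assume $\rho_0^2<c$. The Schwarz lemma for the seminorm $\osc_{\tau B_0}$ gains a factor $C\rho^{2m}=C\rho^n$. So the supertrace of the Dirichlet heat kernel of $\sD^2$ on $B_k$ has oscillation at most $C2^{kN_0}\tau^\vartheta$ on $\tau B_0$. Lemma~\ref{lem:osc}, applied in the original gauge on $B_\kappa$, gives the same bound with $k=\kappa+1$ for the heat kernel on $M$. Combining this with~(\ref{eq:dyadic}) and Proposition~\ref{prop:key} we get, for $1\leq k\leq\kappa+1$,
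\[
\osc_{\tau B_0}\Str_yT_k(y,y)\leq C_N\min\big(2^{kN_0}\tau^\vartheta,\ 2^{-kN}\tau^{-n}\big)\leq C2^{-k}\tau^{\vartheta/2}.
\]
For the last inequality, take the geometric mean with weight $\frac{\vartheta}{2(\vartheta+n)}$ on the second bound, and take $N$ large.

Thus $\osc_{\tau B_0}\Omega_t\leq C\tau^{\vartheta/2}$ uniformly in $t$. Summing over dyadic values of $\tau$ gives $|\Omega_t(x)-\avg_{\tau B_0}\Omega_t|\leq C\tau^{\vartheta/2}$. For fixed $\tau$, Lemma~\ref{lem:blowup} shows that $\avg_{\tau B_0}\Omega_t\to\Omega(x)$. Letting $\tau\to0$ completes the proof.
\end{proof}

As an application we consider the cochains computed in~\cite{Po}. Let $\gamma$ be the grading if $n$ is even and $\gamma=1$ if $n$ is odd, and put $c_n=(4\pi)^{-n/2}\tr_\sS(\gamma c^1\cdots c^n)$.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:strong}, let $l\leq n$ have the parity of $n$ and let $f^0,\ldots,f^l$ be Lipschitz functions. Then
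\begin{multline*}
\lim_{t\to0^+}t^{\frac l2}\Tr\big(\gamma f^0[\sD,f^1]\cdots[\sD,f^l]e^{-t\sD^2}\big)\\
=c_n\int_Mf^0df^1\wedge\cdots\wedge df^l\wedge\hat A(R^M)\wedge\Ch(F^\cE).
\end{multline*}
\end{corollary}
\begin{proof}
We have $[\sD,f]=c(df)$. On Clifford elements with the parity of $n$, the functional $\tr_\sS(\gamma\,\cdot)$ only sees the part of degree $n$. So $\sigma_je^{-t\sD^2}$ does not contribute if $2j<n-l$. By~(\ref{eq:symbol}) its contribution tends to $0$ if $2j>n-l$, and to the stated limit if $2j=n-l$.
\end{proof}

For smooth data these limits are, up to constants, the only nonzero terms of the CM cocycle~\cite[Sect.~4 and 5]{Po}. The other terms involve iterated commutators with $\sD^2$, which need not be defined here.

\section{The local index formula (weak form)}\label{sec.weak}
In this section $n=2m\geq4$, and the curvature is no longer assumed to be a function.

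\begin{theorem}\label{thm:weak}
Let $(g,\nabla^\cE)$ be of class $W^{s,p}$, with $1-\frac2n<s<1$ and $\frac n{1+s}\leq p\leq\infty$. There is a distribution $\Omega$ such that, for all small $t$ and all $f\in C^\infty(M)$,
\begin{equation}\label{eq:weak}
|\Str(fe^{-t\sD^2})-\acou\Omega f|\leq C\|df\|_{L^\infty}\,t^{\frac12-\frac n4(1-s)}.
\end{equation}
If smooth pairs converge to $(g,\nabla^\cE)$ and are bounded in $W^{s,p}$, then their Atiyah-Singer forms converge to $\Omega$ as distributions.
\end{theorem}

\begin{proof}
The pair is admissible, since $W^{s,p}\subset L^n$. As $[\sD,f]=c(df)$ and $\sD$ is odd,
\begin{equation}\label{eq:derivative}
\frac d{dt}\Str(fe^{-t\sD^2})=\frac12\Str\big(c(df)\sD e^{-t\sD^2}\big).
\end{equation}
The operator $c(df)\sD$ contains two Clifford variables, so a direct count of degrees would only give the power $\eps^{m-1}$. The next lemma recovers the missing power. It adapts the device by which Bismut and Freed~\cite{BF} prove the local regularity of the eta function.

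\begin{lemma}\label{lem:current}
If $\psi$ is a measurable one-form supported in $B_0$ with $|\psi|\leq1$, then for all $N$
\[
|\Str(c(\psi)\,t\sD e^{-t\sD^2})|\leq C_Nr^N+C_Nr\sum_{k=1}^\kappa2^{-kN}\eps(B_k)^m.
\]
\end{lemma}
\begin{proof}
For $W$ as in~(\ref{eq:Delta}) put $\dot T_k(\Delta,W)=-\partial_\mu T_k(\Delta+\mu W)|_{\mu=0}$. If the lower order part of $\Delta$ has size at most $\delta_0$ on $B_k$, then (\ref{eq:dyadic}) and Cauchy's inequality in $\mu$ give
\begin{equation}\label{eq:dotT}
\|\dot T_k(\Delta,W)\|_1\leq C_N2^{-kN}|W|_{B_k},\qquad k\leq\kappa.
\end{equation}
The operator $\sD$ has the form of $W$, and $1_{B_0}t\sD e^{-t\sD^2}1_{B_0}=\sum_{k=1}^{\kappa+1}\dot T_k(\sD^2,\sD)$. By the same argument the last term is $\op O(r^N)$ in trace norm.

Fix $k\leq\kappa$ and a good gauge on $B=B_k$, and drop $h$ from the notation. Put $\rho=2^kr$, $\eps=\|\Gamma\|_{L^n(B)}$ and $\Delta=\Delta[e,\Gamma]$. It suffices to show that
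\begin{equation}\label{eq:goal}
|\Str(c(\psi)\dot T_k(\Delta,\sD))|\leq C_N2^{-kN}\rho\,\eps^m.
\end{equation}

Let $\cP$ be the averaged homotopy operator of the ball~\cite[Sect.~4]{IL}. On forms of positive degree it satisfies $d\cP+\cP d=1$ and $|\cP\omega(x)|\leq C\int_B|x-y|^{1-n}|\omega(y)|dy$. So it has norm at most $C\rho$ on $L^n$ and on $L^\infty$. Define
\[
\xi=\cP\Theta,\qquad\zeta=\Theta-d\xi-[\Gamma,\xi]=\cP d\Theta-[\Gamma,\xi].
\]
Both take values in the span of the $c^a$. By~(\ref{eq:torsion}) we have $|d\Theta|\leq C|\Gamma|$, and so
\begin{equation}\label{eq:xi}
\|\xi\|_{L^\infty}+\|d\xi\|_{L^n}\leq C\rho,\qquad\|\zeta\|_{L^n}\leq C\rho\,\eps.
\end{equation}
In particular multiplication by $\xi$ preserves $H^1_0$ and $H^{-1}$.

Let $\nabla'_j=\partial_j-\beta_j+\Gamma_j$. Then $[\nabla_j,\xi]=[\nabla'_j,\xi]=\Theta_j-\zeta_j$. Since $\sD$ is symmetric, $\sD=\Theta_jg^{ij}\nabla_i=\nabla_j'g^{ij}\Theta_i$. Hence~(\ref{eq:model}) gives $\sD=W_1-\frac12[\Delta,\xi]$, where
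\begin{multline*}
2W_z=(\partial_j-\beta_j+z\Gamma_j)g^{ij}\zeta_i+\zeta_jg^{ij}(\partial_i+\beta_i+z\Gamma_i)\\
+[\partial_i,[Y^i,\xi]]-[Y^i,(\partial_i\xi)]+[Z,\xi].
\end{multline*}
Here $\xi$, $\zeta$, $Y^i$ and $Z$ do not depend on $z$. For the Dirichlet realization on $B_k$ or $B_{k-1}$, Duhamel's formula gives
\[
-\partial_\mu e^{-t(\Delta+\mu[\Delta,\xi])}\big|_{\mu=0}=\int_0^te^{-\tau\Delta}[\Delta,\xi]e^{-(t-\tau)\Delta}d\tau=[\xi,e^{-t\Delta}].
\]
As $\xi$ is odd, it follows that
\begin{equation}\label{eq:split}
\Str(c(\psi)\dot T_k(\Delta,\sD))=\Str(c(\psi)\dot T_k(\Delta,W_1))-\tfrac12\Str\big((c(\psi)\xi+\xi c(\psi))T_k\big).
\end{equation}
The anticommutator is a scalar function bounded by $C\rho$. So the last term satisfies the bound~(\ref{eq:goal}), by Proposition~\ref{prop:key}.

For the other term consider $F(z)=\Str(c(\psi)\dot T_k(\Delta[e,z\Gamma],W_z))$ on the disc $|z|\eps<\delta$. There $|W_z|_B\leq C\rho\,\eps$ by~(\ref{eq:xi}), so $|F|\leq C_N2^{-kN}\rho\,\eps$ by~(\ref{eq:dotT}). Since $[\cC_2,c^a]\subset\cC_1$, the constant term of $W_z$ has coefficients in $\cC_1$. Its term in $z$ has coefficients in $\cC_3$. As in Lemma~\ref{lem:degree}, the coefficient of $z^l$ in $c(\psi)\dot T_k(\Delta[e,z\Gamma],W_z)$ therefore has Clifford degree at most $2l+2$. Thus $F$ is divisible by $z^{m-1}$, and the Schwarz lemma gives~(\ref{eq:goal}).
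\end{proof}

Next we estimate $\eps(B)$. Let $[a]_B$ be the $W^{s,p}$ seminorm of $a$ on $B$. Thus $[a]_B^p=\iint_{B\times B}|a(x)-a(y)|^p|x-y|^{-n-sp}dx\,dy$ for $p<\infty$, and $[a]_B$ is the H\"older seminorm for $p=\infty$.

\begin{lemma}\label{lem:eps}
For a ball $B$ of radius $\rho$ we have
\[
\eps(B)\leq C\rho^{1+s-\frac np}[a]_B+C\nu^2,\qquad\nu=\big\|1+|a|\big\|_{L^n(B)}.
\]
\end{lemma}
\begin{proof}
Take the center as origin and let $a_B,g_B$ be the means of $a,g$ on $B$. Consider the constant $\fg$-valued form $\bar\Gamma=\Phi(0,g_B)a_B+\Phi_0(0,g_B)$. We have $\rho(1+|a_B|)\leq C\nu$ and $\||x|+|g-g_B|\|_{L^n(B)}\leq C\rho\nu$. So~(\ref{eq:torsion}) gives
\[
\|\Gamma-\bar\Gamma\|_{L^n(B)}\leq C\|a-a_B\|_{L^n(B)}+C\nu^2.
\]
For $h=\exp(-x^i\bar\Gamma_i)$ we have $|\bar\Gamma^h|\leq C\rho|\bar\Gamma|^2$, hence $\|\bar\Gamma^h\|_{L^n(B)}\leq C\nu^2$. As $\Gamma^h=\bar\Gamma^h+h^{-1}(\Gamma-\bar\Gamma)h$, it remains to use the Sobolev-Poincar\'e inequality $\|a-a_B\|_{L^n(B)}\leq C\rho^{1+s-n/p}[a]_B$.
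\end{proof}

Cover $M$ by $\op O(r^{-n})$ balls $B_0^\iota$ of radius $r$, with centers on a lattice of mesh comparable to $r$ in each chart. Each point lies in at most $C2^{kn}$ of the balls $B_k^\iota$. Since $p>m$, Lemma~\ref{lem:eps} and H\"older's inequality give
\[
\sum_\iota\eps(B_k^\iota)^m\leq C(2^kr)^{m(1+s-\frac np)}r^{-n(1-\frac mp)}2^{\frac{knm}p}+C2^{kn}\leq C2^{kn}r^{-m(1-s)}.
\]
Split $df$ into pieces with disjoint supports in the $B_0^\iota$ and apply Lemma~\ref{lem:current} to~(\ref{eq:derivative}). We get
\[
\Big|t\frac d{dt}\Str(fe^{-t\sD^2})\Big|\leq C\|df\|_{L^\infty}\,r^{1-m(1-s)}.
\]
The exponent is positive precisely when $s>1-\frac2n$. Integrating shows that $\acou\Omega f=\lim\Str(fe^{-t\sD^2})$ exists and satisfies~(\ref{eq:weak}).

Finally, the constant in~(\ref{eq:weak}) and the range of $t$ are uniform along a convergent sequence of pairs which is bounded in $W^{s,p}$. For fixed $t$ the supertraces converge, by Proposition~\ref{prop:sa}. Hence so do the limits $\acou\Omega f$. For a smooth pair $\Omega$ is the Atiyah-Singer form, by~(\ref{eq:LIT}).
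\end{proof}

\section{Optimality of the exponents}\label{sec.sharp}
In this section we show that the local index theorem fails for all the remaining exponents.

\begin{theorem}\label{thm:sharp}
Let $n=2m\geq4$, and let $M$ and $\cE$ be as in Section~\ref{sec.dirac}.\smallskip

1) There is a pair, of class $W^{1-2/n,p}$ for all $\frac n2<p\leq\infty$, such that $\Str(fe^{-t\sD^2})$ is unbounded as $t\to0^+$ for some $f\in C^\infty(M)$.\smallskip

2) There is a pair, of class $C^s$ for all $s<1$, such that $\Str_xk_t(x,x)$ is unbounded in $L^1$ as $t\to0^+$.\smallskip

\noindent In 1) and 2) the metric can be taken smooth. If $4$ divides $n$, the connection $\nabla^\cE$ can be taken smooth instead.\smallskip

3) If $q\geq m$, there is a pair, of class $W^{s,p}$ whenever $(1+s)p<n$, such that $\sD$ is selfadjoint on $H^1$ and $e^{-t\sD^2}$ is trace-class, but $\Str e^{-t\sD^2}$ is a constant different from $\acou{\hat A(M)\Ch(\cE)}{[M]}$.
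\end{theorem}

Part 3) excludes $(1+s)p<n$, because the integral of any limit of Atiyah-Singer forms of $\cE$ is that characteristic number. Suppose $(1+s)p\geq n$, and recall that $C^{s'}\subset W^{s,p}$ for $s<s'$. Then 1) excludes distributional convergence for $s\leq1-\frac2n$, and 2) excludes $L^1$ convergence for $s<1$. Together with Theorems~\ref{thm:strong} and~\ref{thm:weak}, this proves the two equivalences stated in the introduction.

\begin{proof}
For 1) and 2) we use lacunary sums of plane waves, as in the counterexamples for Jacobians in~\cite{BN}. Write the Atiyah-Singer form as $\Pi(K,\ldots,K)$, where $\Pi$ is a real invariant symmetric $m$-linear form on $\fg$. Take coordinates $(x_1,\ldots,x_m,y_1,\ldots,y_m)$ and a cut-off $\chi\geq0$ supported near the origin, with $\chi(0)=1$. For $i<m$ put $\ell_i=x_i$ and $u_i=\sin N\ell_i$. For $i=m$ put
\begin{align*}
&\ell_m=x_1+\cdots+x_{m-1},&&u_m=\cos N\ell_m&&\text{in case 1)},\\
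&\ell_m=x_m,&&u_m=\sin N\ell_m&&\text{in case 2)}.
\end{align*}
Let $v_i$ satisfy $dv_i=u_id\ell_i$ and $|v_i|\leq1/N$. Given a smooth pair and $0<\lambda\leq1$, we make one of the two changes
\begin{equation}\label{eq:change}
\nabla^\cE\to\nabla^\cE+\sqrt{-1}\,\lambda\chi\sum u_idy_i,\qquad g\to g+2\lambda\chi\sum v_idy_i^2.
\end{equation}
For the second one we identify the two metrics on $TM$ by the square root, as in Section~\ref{sec.dirac}. By Koszul's formula, adding $\dot g$ to $g$ changes $g(\nabla_ZY,Y')$ by $\frac12\nabla_Y\dot g(Z,Y')-\frac12\nabla_{Y'}\dot g(Z,Y)$, up to a term linear in $\nabla\dot g$ whose coefficients are smooth in $\dot g$ and vanish at $\dot g=0$. So in both cases the connection on $TM\oplus\cE$ changes by
\[
\eta=\lambda\chi\sum u_iX_i\,dy_i+\eta',\qquad\eta'=\op O(\lambda/N),\quad\partial\eta'=\op O(\lambda).
\]
Here $X_i=\sqrt{-1}\op{id}_\cE$ for the first change. For the second, $X_i$ is the skew endomorphism that $g$ associates with $d\ell_i\wedge dy_i$. For $0\leq\tau\leq1$ the curvature of $\nabla+\tau\eta$ is, as $N\to\infty$,
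\begin{equation}\label{eq:Ktau}
K_\tau=\tau\lambda\chi\sum X_i\,du_i\wedge dy_i+\op O(1).
\end{equation}

Put $\varpi=\Pi(X_1,\ldots,X_m)$. For the first change this is a nonzero constant. For the second, its value at the origin is a polynomial in the covectors $dx_i,dy_i$. Substitute one unit covector for all the $dx_i$, and an orthogonal one for all the $dy_i$. We obtain a nonzero multiple of the coefficient of $x^m$ in $\frac{x/2}{\sinh(x/2)}$, which does not vanish when $m$ is even. So $\varpi(0)\neq0$ in generic coordinates. In either case we can arrange that $\varpi$ has a fixed sign and is bounded away from $0$ on the support of $\chi$, for all metrics in a $C^0$ neighborhood of the initial one.

In case 1) take $\lambda=cN^{-s_0}$, where $s_0=1-\frac1m$, and take $f$ equal to $x_m$ on the support of $\chi$. The Atiyah-Singer form changes by $d\Xi$, where $\Xi=m\int_0^1\Pi(\eta,K_\tau,\ldots,K_\tau)d\tau$. By~(\ref{eq:Ktau}),
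\[
\Xi=(m-1)!\,c^m\chi^m\varpi\sum_iN^{1-m}u_idy_i\wedge\bigwedge_{l\neq i}(du_l\wedge dy_l)+\op O(N^{-1/m}).
\]
Each term of the sum is a periodic function of $Nx$ with mean $2^{1-m}dy_m\wedge\bigwedge_{l<m}(dx_l\wedge dy_l)$. Hence $\int f\Omega$ changes by
\begin{equation}\label{eq:increment}
-\int df\wedge\Xi=\pm\,m!\,2^{1-m}c^m\int\chi^m\varpi\,dx\,dy+\op o(1),
\end{equation}
with a fixed sign.

We now repeat the change with $c_k=k^{-1/m}$ and increasing powers of two $N_k$. If the $N_k$ grow fast enough, the metrics stay in the above neighborhood. Moreover, by~(\ref{eq:increment}) the Atiyah-Singer forms $\Omega^k$ of the successive smooth pairs satisfy $|\int f\Omega^k|\to\infty$, since $\sum c_k^m=\infty$. After step $k$, use~(\ref{eq:LIT}) to choose $t_k<1/k$ such that the pointwise supertrace of the $k$-th pair at time $t_k$ is within $1$ of $\Omega^k$ in $L^1$. The changes tend to $0$ in $C^1\times C^0$ as $N\to\infty$. So by Proposition~\ref{prop:sa} we can take all later frequencies so large that, for the limit pair,
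\begin{equation}\label{eq:hump}
\|\Str_xk_{t_k}(x,x)-\Omega^k\|_{L^1}\leq2\qquad\text{for all }k.
\end{equation}
Thus $\Str(fe^{-t_k\sD^2})$ is unbounded.

For the limit pair, $a$ is the sum of a smooth function and of $a'=\sum c_kN_k^{-s_0}a_k$, where $|a_k|\leq C$ and $|\partial a_k|\leq CN_k$. Therefore
\[
|w|^{-s_0}\|a'(\cdot+w)-a'\|_{L^\infty}\leq C\sum_kc_k\min\big((N_k|w|)^{-s_0},(N_k|w|)^{1-s_0}\big).
\]
By Young's inequality for sequences, the norm of the right-hand side in $L^p(|w|^{-n}dw)$ is at most $C\|(c_k)\|_{\ell^p}$. This is finite for $m<p\leq\infty$, which proves 1).

In case 2) take $\lambda=N^{-1}\log N$. By~(\ref{eq:Ktau}) the new Atiyah-Singer form is
\[
m!\,(\log N)^m\chi^m\varpi\bigwedge_i\cos(Nx_i)\,dx_i\wedge dy_i+\op O((\log N)^{m-1}),
\]
and its $L^1$ norm tends to infinity with $N$. The same induction gives~(\ref{eq:hump}) with $\|\Omega^k\|_{L^1}\to\infty$. The limit pair is of class $C^s$ for all $s<1$, since $\sum N_k^{s-1}\log N_k<\infty$.

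For 3) we use the singular gauge transformations familiar from Yang-Mills theory (compare~\cite{Uh2}). By Bott periodicity, for $q\geq m$ there is a smooth map $u:S^{n-1}\to U(q)$ which is the clutching function of a bundle on $S^n$ with $\int\Ch=1$. Trivialize $\cE$ on a coordinate ball around a point $x_0$. Define $\cE'$ by gluing $\cE|_{M\setminus x_0}$ to the trivial bundle on this ball by $h(x)=u(x/|x|)$. The characteristic numbers of $\cE'$ and $\cE$ differ by $\pm1$.

Take the metric $g_0$ and a smooth unitary connection on $\cE'$ which is trivial near $x_0$, and transport it to $\cE$. Near $x_0$ its connection form is homogeneous of degree $-1$ and smooth off $x_0$. So it lies in $W^{s,p}$ whenever $(1+s)p<n$. Since $|dh|\leq C/|x|$, Hardy's inequality shows that $h$ and $h^{-1}$ preserve $H^1$. Hence the operator~(\ref{eq:dirac}) with domain $H^1$ is equivalent, by an even unitary, to the smooth Dirac operator twisted by $\cE'$. By the smooth index theorem, $\Str e^{-t\sD^2}$ is the characteristic number of $\cE'$.
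\end{proof}

\end{document}
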